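\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\C{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cG{{\mathcal G}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cO{{\mathcal O}}
\def\cR{{\mathcal R}}
\def\cS{{\mathcal S}}
\def\cZ{{\mathcal Z}}
\def\fa{{\mathfrak a}}
\def\eps{\varepsilon}
\def\tor{{\rm tor}}
\def\cyc{{\rm cyc}}
\def\ord{{\rm ord}}
\def\Jac{{\rm Jac}}
\def\la{\langle}
\def\ra{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\title[Torsion on Elliptic Curves]{Torsion on Elliptic Curves Over Number Fields:\\ The Exponent $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an elliptic curve over a number field of degree $d$ has $O_\eps(d^{3/2+\eps})$ rational torsion points. This removes the Szpiro ratio from a bound of Petsche. The proof plays Kato's theorem on modular abelian varieties of analytic rank zero against a Vojta inequality on the square of a modular curve.
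\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over a number field $k$ of degree $d$. By a theorem of Merel \cite{Merel}, the order of $E(k)_\tor$ is bounded in terms of $d$ alone; see \cite{Yap} for a recent new proof. The explicit bounds of Oesterl\'e (cf.\ \cite{DKSS}) and Parent \cite{ParentI} are exponential in $d$, and the polynomial bounds in the literature either restrict $E$ or depend on it. Hindry-Silverman \cite{HSII} obtain $O(d\log d)$ when $j_E$ is integral, Clark-Pollack \cite{CPI} obtain $O(d\log\log d)$ in the CM case, and Bourdon \cite{Bourdon} obtains $O_\eps(d^{1+\eps})$ for non-CM curves with $j_E\in\Q$. The bounds of Masser \cite{Masser} and David \cite{David} involve the height of $E$. Refining \cite{HSI}, Petsche \cite{Petsche} proved that
\begin{equation}\label{petsche}
|E(k)_\tor|\leq c_1d\sigma^2\log(c_2d\sigma^2).
\end{equation}
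Here $\sigma$ is the Szpiro ratio: the logarithmic norm of the minimal discriminant divided by that of the conductor, or $1$ if the conductor is trivial. No bound for $\sigma$ is known, even over $\Q$. Our main result dispenses with it.

\begin{thm}\label{main}
For every $\eps>0$ there is a constant $c(\eps)$ such that
\[
|E(k)_\tor|\leq c(\eps)\,d^{3/2+\eps}
\]
for every number field $k$ of degree $d$ and every elliptic curve $E/k$.
\end{thm}

When $\sigma$ is small, the first step of the proof gives more. The following combined statement contains both Theorem~\ref{main} and, up to the values of the constants, $(\ref{petsche})$.

\begin{thm}\label{hybrid}
With the same notation,
\[
|E(k)_\tor|\ll_\eps d\log 2d+\min\{\sigma^2,d^{3/2}\}^{1+\eps}.
\]
\end{thm}

The conjectured bound is $O(d\log\log d)$, which CM curves show would be best possible; cf.\ \cite{CPII}. We do not reach the exponent $1$. The principal loss is the height of the auxiliary sections in Lemma~\ref{siegel}.

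\medskip

Here is an outline of the proof. A large torsion group gives a Galois orbit $D$ of small degree $d$ on a modular curve $X$. Fourier averaging of local heights, as in \cite{HSI}, \cite{Petsche}, shows that $h=h(j_E)$ is very large. By Kato's theorem, a smooth truncation of $\sum T_r/r$ almost annihilates the class of $D$ in the Mordell-Weil group of the Jacobian. The N\'eron-Tate pairings $\la D,T_rD\ra$ with $r>1$ are essentially non-positive. This allows us to sieve out the small $r$, and to conclude that $\la D,sD\ra$ is substantially negative for a correspondence $s$ involving only large $r$. Two interpolation determinants, built from sections on $X\times X$ vanishing along Hecke curves, then give a contradiction. The first shows that $\la D,D\ra$ is not too small, and the second that $\la D,sD\ra$ is not too negative.

Rank zero quotients enter the subject through the work of Mazur, Kamienny and Merel. Parent \cite{ParentII} combined the winding quotient with Mumford's repulsion principle to bound heights of quadratic points on $X_0(p)$; this is the closest precedent for our method that we know in the literature. The auxiliary divisors are modelled on those of Vojta \cite{Vojta}, and interpolation determinants are due to Laurent. Lemma~\ref{rigid} is in the spirit of Clozel-Ullmo \cite{CU}, and we normalize $E$ in its isogeny class by an argument of Elkies \cite{Elkies}.

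\section{Modular Curves over Number Fields}

This section sets up notation and collects the standard facts that we use. Let $G=\Z/m\times\Z/n$ with $m\mid n$, and put $N=mn$. Except in Lemma~\ref{large}, we assume that $24\mid m$ and that $N$ is large. Fix $0<\eps<1/10$, and put
\[
\delta=\eps/100,\qquad R=N^{1+\delta}.
\]
We write $a\lesssim b$ for $a\leq N^{o(1)}b$, where the $o(1)$ depends only on $N$ and $\eps$.

Let $X/\Q$ be the compactified fine moduli curve of pairs $(E,\iota)$, where $\iota:G\to E$ is an injective homomorphism. It has $\varphi(m)$ geometric components, which we simply call components; they are distinguished by the Weil pairing on $G[m]$. Each is the modular curve of $\Gamma(m)\cap\Gamma_1(n)$, a conjugate of $\Gamma_0(N)\cap\Gamma_1(n)$. Let $g$ be the degree of $j$ on a component, and $V=\varphi(m)g$. A component has $\lesssim N$ cusps, and its gonality is $\gg g$ by Abramovich \cite{Abramovich}. Let $\cA$ be the group of automorphisms of $G$ which are trivial on $G[24]$, and $\cZ\subset\cA$ the subgroup of scalars. The group $\cA$ acts on $X$, freely away from the cusps, and
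\begin{equation}\label{sizes}
V=N^{2+o(1)},\qquad |\cA|=m^2N^{1+o(1)},\qquad |\cZ|=nN^{o(1)}.
\end{equation}

For $a$ and $r$ prime to $N$, let $\la a\ra(E,\iota)=(E,a\iota)$, and let $T_r$ (resp.\ $T_r^\cyc$) send $(E,\iota)$ to the sum of its quotients by the subgroups (resp.\ cyclic subgroups) of order $r$. These correspondences are defined over $\Q$ and commute with $\cA$. The transpose of $T_r$ is $T_r^*=\la r\ra^{-1}T_r$, and
\begin{equation}\label{hecke}
T_r=\sum_{a^2\mid r}\la a\ra T^\cyc_{r/a^2},\qquad T_rT_{r'}=\sum_{a\mid(r,r')}a\la a\ra T_{rr'/a^2}.
\end{equation}
For $1\leq B\leq R$, we say that $s$ is \emph{of type $B$} if $s=\sum s_rT_r$, summed over the $r\in[B,R]$ prime to $N$, with rational coefficients $0\leq s_r\leq1/r$. We also regard $s$ as a $\Q$-divisor on $X\times X$.

By Eichler-Shimura theory, $\Jac={\rm Pic}^0(X)$ is $\Q$-isogenous to a product of the simple abelian varieties $A_f$ attached to newforms $f$ of weight $2$, and $T_r$ acts on each isotypic factor through the coefficient $a_r(f)$. In particular $T_r$ is central in ${\rm End}_\Q(\Jac)$. Each $f$ comes from twisting a form on $\Gamma_0(N)\cap\Gamma_1(n)$ by a character modulo $m$, so its level divides ${\rm lcm}(N,m^2,mn)=N$ (\cite{ShimuraI}, Prop.~3.64). Kato (\cite{Kato}, Cor.~14.3) proved that $A_f(\Q)$ is finite if $L(f,1)\neq0$, a condition which is invariant under conjugation of $f$ \cite{ShimuraII}. Hence
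\begin{equation}\label{kato}
L(f,1)=0\quad\text{whenever the eigenvalues of $f$ occur in }\Jac(\Q)\otimes\C.
\end{equation}

\medskip

We will also work on quotients $X'=X/H'$, where $H'\subset\cA$ has order $\theta$. We write $g'$ for the degree of $j$ on a component of $X'$, and $V'=V/\theta$. Give $L=j^*\cO(1)$ the pull-back of the Weil metric. Its height is $h(x)=h(j(x))\geq0$, the absolute logarithmic Weil height. Sums $\sum_v$ over places are normalized as for this height, except in Lemma~\ref{large}. For a section $F$ of a product of pull-backs of $L$, put $h(F)=\sum_v\log\sup\|F\|_v$.

On a component of $X'$ the curvature of $L$ at $v$ is $g'\mu_v$, where $\mu_v$ is a probability measure. It lies over the unit circle if $v$ is infinite, and over the Gauss point of the Berkovich line if $v$ is finite. Let $\cG_v(x,y)$ be the symmetric Green function with $dd^c\cG_v(x,\cdot)=\mu_v-\delta_x$ and $\int\cG_v(x,\cdot)\,d\mu_v=0$ (cf.\ \cite{Zhang}). We put $\cG_v(x,y)=0$ for points on different components. These functions metrize the line bundle of the diagonal. The resulting height $(x,y)$ is defined for all $x,y\in X'(\bar\Q)$, and equals $\sum_v\cG_v(x,y)$ if $x\neq y$. For a covering $\pi$ of curves over the $j$-line, uniqueness of Green functions gives
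\begin{equation}\label{cover}
\cG_v(\pi x,y)=\cG_v(x,\pi^*y),\qquad (\pi x,y)=(x,\pi^*y).
\end{equation}

To a point $x$ we attach the class of $x-j^*(\infty)/g'$ on its component. This is compatible with Hecke correspondences, by the Manin-Drinfeld theorem. Let $\la\,,\ra$ be the N\'eron-Tate pairing of these classes and $\|\ \|$ the associated norm; the adjoint of $T_r$ is $T_r^*$. By the Faltings-Hriljac theorem, $\la\,,\ra=-(\,,)$ on divisors of degree zero. Applying $(\ref{cover})$ to $j$, we obtain
\begin{equation}\label{nt}
\la x,y\ra=-(x,y)+\frac{h(x)+h(y)}{g'}
\end{equation}
for $x,y$ on the same component. For points on different components both pairings vanish.

\section{Some Preliminary Lemmas}

We begin by showing that a large torsion group forces a large height. Let $\tau(n)$ be the number of divisors of $n$.

\begin{lem}\label{large}
There is an absolute constant $c_0$ with the following property. If $G\subset E(k)$ and $N\geq c_0d\log2N$, then $j_E$ is not integral, and $h=h(j_E)$ and $\sigma$ satisfy
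\[
dh\gg nN/\tau(n),\qquad \sigma\gg n/\tau(n).
\]
\end{lem}

\begin{proof}
Let $d_v$ be the local degrees and $\lambda_v$ the N\'eron functions (\cite{Silverman}, Ch.~VI), so that $\sum_vd_v\lambda_v=0$ on $G\setminus\{0\}$. Put $a_v=d_v\log^+|j_E|_v$ for finite $v$, and $a_v=d_v(1+\log^+|j_E|_v)$ for infinite $v$. We construct even functions $\lambda_v^*$ on $G$ with nonnegative Fourier coefficients, and characters $\chi_v$ whose coefficient in $d_v\lambda_v^*$ is $\gg a_v$.

Let $v$ be finite. If $a_v=0$, put $\lambda_v^*=0$. Otherwise Tate's uniformization, over an extension of degree at most $2$, gives a homomorphism $r_v:G\to\R/\Z$ killed by $2\,\ord_v(j_E)$. Put $\chi_v=e^{2\pi ir_v}$ and
\[
\lambda_v^*=\tfrac12{\bf B}_2(r_v)\log|j_E|_v=\frac{\log|j_E|_v}{4\pi^2}\sum_{l\neq0}\frac{\chi_v^l}{l^2}.
\]
In both cases $\lambda_v^*\leq\lambda_v$ away from $0$. In the second, if $q_v$ is the order of the residue field,
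\begin{equation}\label{order}
a_v\geq\tfrac12\ord(\chi_v)\log q_v.
\end{equation}

Let $v$ be infinite, with period lattice $\Z+z\Z$ and $z$ reduced. The Fourier coefficients of $\lambda_v$ are $c_\omega=\Im z/(2\pi|\omega|^2)$, indexed by the nonzero periods. Following Elkies (cf.\ \cite{BP}), let $\lambda_{v,t}$ have coefficients $c_\omega e^{-t/c_\omega}$. Positivity of the heat kernel gives $\partial_t\lambda_{v,t}\leq1$. Hence $\lambda_v^*=\lambda_{v,1/N}$ satisfies $\lambda_v^*\leq\lambda_v+1/N$, and $\lambda_v^*(0)\ll\Im z+\log N$. Let $\chi_v$ be the character indexed by $\omega=1$, and recall that $d_v\Im z\asymp a_v$.

The function $F=\sum d_v\lambda_v^*$ satisfies $F(0)\ll d(h+\log N)$, and $F\leq d/N$ elsewhere on $G$. Summing $(1+\Re\chi)F$ over $G$ gives, for every character $\chi$,
\begin{equation}\label{mass}
\sum_{\chi_v=\chi}a_v\ll d(h+\log N)/N.
\end{equation}
Since $a_v\geq1$ at infinite places, $h\geq\log N$ if $c_0$ is large, and the right side of $(\ref{mass})$ is $\ll dh/N$. The infinite places thus contribute $O(d^2h/N)$ to $\sum a_v\geq dh$, and so the finite places contribute at least $dh/2$. In particular $j_E$ is not integral.

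At most $me$ characters have order $e$. So $(\ref{mass})$ shows that for a small absolute $c>0$, the places with $\ord(\chi_v)\leq cn/\tau(n)$ contribute at most $dh/4$. Applying $(\ref{order})$ and $(\ref{mass})$ at one of the remaining finite places gives $n/\tau(n)\ll dh/N$.

The logarithmic norm of the minimal discriminant is at least $dh/2$. By $(\ref{order})$ and $(\ref{mass})$, the multiplicative places contribute $\ll(dh/N)\sum_\chi1/\ord(\chi)\leq dh\tau(n)/n$ to that of the conductor. At an additive place over $p$, the prime-to-$p$ part of $N$ is at most $4$, so that $p\mid N$, and the conductor exponent is at most $8\,\ord_v(p)$ (\cite{Silverman}, \S\S IV.9--10). These places contribute at most $8d\log N\ll dh\tau(n)/n$.
\end{proof}

Next we bound the Green functions of $X'$ from below.

\begin{lem}\label{green}
We have $\cG_v\geq-\epsilon_v/g'$, where $\epsilon_v\geq0$ and $\sum_v\epsilon_v\ll n$.
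\end{lem}

\begin{proof}
By $(\ref{cover})$ it suffices to treat a component of the full level curve $X(n)$, whose degree over the $j$-line we again call $g'$. By the minimum principle we may assume that $x$ and $y$ lie in the support of $\mu_v$. At finite places not dividing $n$ the curve has good reduction, and $\cG_v\geq0$.

Suppose $v\mid p$ and $p^a\,\|\,n$. The Katz-Mazur model over $\Z_p^{\rm ur}[\zeta_{p^a}]$ is regular and finite over the $j$-line. Its special fibre is reduced and consists of $P=p^a+p^{a-1}$ Igusa curves, any two of which meet at each of the $S=\frac{p-1}{24}|{\rm SL}_2(\Z/np^{-a})|$ supersingular points (\cite{KM}, Ch.~13). The measure $\mu_v$ is uniform on the corresponding $P$ Berkovich points. On these points, $\cG_v$ is $\log p/\varphi(p^a)$ times the pseudo-inverse of the negative of the intersection matrix. The latter is the Laplacian of a complete graph with weights at least $S$, so its nonzero eigenvalues are at least $PS$. Thus $g'|\cG_v|\leq g'\log p/(\varphi(p^a)PS)\ll p^a$ there.

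Suppose $v$ is infinite, and let $K_t$ be the hyperbolic heat kernel minus the reciprocal of the area. Then
\[
\cG_v(x,y)=2\pi\int_0^\infty K_t(\delta_x-\mu_v,\delta_y-\mu_v)\,dt.
\]
The terms involving $\mu_v$ are $1/g'$ times the corresponding terms at level one, and contribute $O(1/g')$. We have $K_t(x,y)\geq-O(1/g')$ for all $t$. Since $|j(x)|=|j(y)|=1$, the values $K_1(x,x)$ and $K_1(y,y)$ are bounded. Selberg's lower bound $3/16$ for the nonzero spectrum then gives $|K_t(x,y)|\ll e^{-3t/16}$ for $t\geq1$. Splitting the integral at $t=6\log g'$, we get $\epsilon_v\ll\log n$.
\end{proof}

The lemma has two immediate consequences. By $(\ref{nt})$, distinct points on a component satisfy the Mumford-type inequality
\begin{equation}\label{mumford}
\la x,y\ra\leq(h(x)+h(y)+O(n))/g'.
\end{equation}
Also, the map $\pi:X'\to X(24)$ is \'etale away from the cusps, so $(\ref{cover})$ gives $(x,x)\leq(\pi x,\pi x)+O(n)$ for non-cuspidal $x$. On the fixed curve $X(24)$, the function $-(z,z)$ is a height for the ample canonical class. Thus, with an absolute constant $c_3>0$,
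\begin{equation}\label{self}
(x,x)\leq-c_3h(x)+O(n).
\end{equation}

The following Schwarz lemma will handle all the local estimates for our determinants.

\begin{lem}\label{schwarz}
Let $\Phi$ be a section of $L^{w_1}\boxtimes\dots\boxtimes L^{w_l}$ on a product of $l$ components of $X'$, defined over $\bar\Q$. For $a<b$ let $Z_{ab}$ be a sum of Hecke correspondences $T_r$, viewed as a divisor in the coordinates $a,b$. If ${\rm div}\,\Phi-\sum Z_{ab}$ is effective and avoids the algebraic point $(z_1,\dots,z_l)$, then
\[
\sum_{a<b}(Z_{ab}z_a,z_b)\leq h(\Phi)+\sum_aw_a\big(h(z_a)+O(n)\big).
\]
\end{lem}

\begin{proof}
Fix a place $v$ and general points $y_1,\dots,y_l$. In its last variable $\Phi$ has $w_lg'$ zeros $y$, and $\log\|\Phi\|=\int\log\|\Phi\|\,d\mu_v-\sum_y\cG_v(y,y_l)$. Applying Lemma~\ref{green} to the zeros that are not prescribed, we get
\[
\log\|\Phi(y_1,\dots,y_l)\|+\sum_{a<l}\cG_v(Z_{al}y_a,y_l)\leq\sup_y\log\|\Phi(y_1,\dots,y_{l-1},y)\|+w_l\epsilon_v.
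\]
By induction on $l$,
\[
\log\|\Phi\|+\sum_{a<b}\cG_v(Z_{ab}y_a,y_b)\leq\log\sup\|\Phi\|+\epsilon_v\sum w_a.
\]
The left side is the logarithmic norm of the quotient of $\Phi$ by the canonical section of $\sum Z_{ab}$. By continuity the bound holds at $(z_1,\dots,z_l)$, where this quotient is nonzero. Now sum over $v$.
\end{proof}

Let $L_1,L_2$ be the pull-backs of $L$ to $X'\times X'$, and put $|C|=L_1\cdot C$ for a curve $C$. Let $s$ be of type $B$, and write $s=\sum s_CC$ with $C$ geometrically irreducible. By $(\ref{hecke})$, $s_C$ is a sum of some of the $s_{a^2r}$ with $r$ fixed. H\"older's inequality bounds the $i$-th power of such a sum by $\lesssim\sum a^2s_{a^2r}^i$, for $i\leq3$. Therefore
\begin{equation}\label{moments}
\sum_C|C|s_C^i\lesssim V'\sum_rrs_r^i\qquad(i=1,2,3).
\end{equation}
On a single product of two components of $X$, the same holds with $g$ in place of $V'$ and with $r$ restricted to one class modulo $m$.

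For rational $\kappa>0$ and sufficiently divisible $M$, let $\cS_M$ be the space of sections of $\kappa M(L_1+L_2)$ over $\bar\Q$ which vanish along $Ms$.

\begin{lem}\label{siegel}
The space $\cS_M$ has a basis such that, for any subset $\{F_l\}$ of it,
\[
\sum_lh(F_l)\leq{\mathcal B}M^3+O(M^2\log M),\qquad\text{where }{\mathcal B}\lesssim V'\sum_rr(\kappa^2s_r+s_r^3).
\]
The constant in the $O$-term may depend on everything but $M$.
\end{lem}

\begin{proof}
Put $w=\kappa M$. Since $j_*\cO_{X'}$ is a sum of line bundles, $H^0(X',L^w)$ has a basis of functions $bj^a$, with $b$ in a fixed finite set and $0\leq a\leq w-a_b$ for fixed integers $a_b$. We use products of these as coordinates. A section whose coordinate vector has height $h_0\geq0$ then has $h(F)\leq h_0+O(\log M)$.

Each component $C$ of $s$ is the image of $\tau\mapsto(\tau,r\tau)$ for some $r\leq R$, under suitable uniformizations of the two factors. Expand $f=F\Delta(\tau_1)^w\Delta(\tau_2)^w$ in the variables $t_i=e^{2\pi\sqrt{-1}\tau_i/n}$, where $\Delta$ is the discriminant form. If $F$ vanishes to order $i$ along $C$, then the restriction of $\binom{t_1\partial/\partial t_1}{i}f$ is a holomorphic modular form of weight $24w+2i$ on $C$. It vanishes as soon as its first $(2w+i)|C|+1$ Fourier coefficients do. Imposing these equations for all $i<s_CM$ and all $C$ defines $\cS_M$. Their number is at most
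\begin{equation}\label{conditions}
M^2\sum_C|C|s_C(2\kappa+s_C)+O(M).
\end{equation}

The forms $bj^a\Delta^w$ have Fourier coefficients in a fixed number field, with bounded denominators. They and their conjugates are $O((c/\Im\tau)^{12w})$ for $\Im\tau\leq1$, with $c$ absolute. The equations of order $i$ involve only exponents $u\leq N^{O(1)}(w+i)$. Cauchy's estimate with $\Im\tau=N^{-O(1)}$, together with $\binom ui\leq(eu/i)^i$, shows that each has height $\ll(w+i)\log N$ for large $M$. By Siegel's lemma in the form of Bombieri-Vaaler \cite{BV}, the solution space has a basis for which the sum of the heights $h_0$ is at most the sum of the heights of the equations, plus $O(M^2\log M)$. So we may take ${\mathcal B}\ll\log N\sum|C|s_C(\kappa+s_C)^2$, and $(\ref{moments})$ finishes the proof.
\end{proof}

\section{Two Inequalities of Vojta Type}

In order to know that our determinants are nonzero, we need a positivity statement on $X\times X$. Call an irreducible curve in $X\times X$ \emph{special} if it is the closure of the image of the graph of an element of ${\rm GL}_2^+(\Q)$ acting on the upper half plane.

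\begin{lem}\label{rigid}
Let $Z\subset X\times X$ be a reduced curve defined over $\Q$, with no fibre as a component. Suppose that its part in each product of two components has degree at most $gN^{-\delta/2}$ over both factors. Then all components of $Z$ are special.
\end{lem}

\begin{proof}
Choose a prime $\ell\ll\log N$ not dividing $N$, and put $T=T_\ell$. Since $T$ is central in ${\rm End}_\Q(\Jac)$, the divisors $ZTx+TZx_0$ and $TZx+ZTx_0$ are linearly equivalent for $x,x_0$ on the same component. On every component their degree is less than the gonality, so they are equal. Fixing $x_0$ and letting $x$ vary, we see that $ZT=TZ$ as correspondences.

A finite set stable under $T$ or $T^*$ consists of cusps. The image under $Z$ of the set of cusps is such a set, so $Z$ takes cusps to cusps. Let $\Sigma$ be the set of non-cuspidal branch points of the first projection from the normalization of $Z$. Away from the cusps the branches of $T$ are local isomorphisms. So the corresponding sets for $TZ$ and $ZT$ are $\Sigma$ and $T^*\Sigma$, and hence $\Sigma$ is empty. The same reasoning applies to the transpose of $Z$. Thus, after normalizing and removing cusps, each component of $Z$ is finite \'etale over both factors. It is therefore the image of the graph of an element of ${\rm PSL}_2(\R)$ commensurating ${\rm PSL}_2(\Z)$, and such an element comes from ${\rm GL}_2^+(\Q)$.
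\end{proof}

\begin{lem}\label{count}
If $C$ is special, $|C|\leq N^5$, and $1\leq Q\leq R$, then
\[
\sum_{r\leq Q,\ (r,N)=1}\max\{0,T_r\cdot C\}\lesssim\Big(\frac{N^\delta Q}{N}+\frac{\sqrt Q}{n}\Big)|C|.
\]
\end{lem}

\begin{proof}
The points $((E,\iota),(E',\iota'))$ of $C$ come with a cyclic isogeny $\phi:E\to E'$ of a fixed degree $b\leq|C|$. Let $\cC$ be the compactified moduli curve of all triples $(\phi,\iota,\iota')$ which are isomorphic to these on Tate modules. It is irreducible over $\Q$ and maps onto the Galois orbit of $C$. So it is enough to prove the inequality for the degrees of the pull-backs to $\cC$.

Given $\phi$, let $\cR$ be the ring of pairs $(A,A')$ of endomorphisms of $H_1(E,\Z)$ and $H_1(E',\Z)$ with $\phi A=A'\phi$. The allowed pairs $(\iota,\iota')$ form one orbit $\cO$ of $(\cR/n)^\times$, and $L_1$ has degree at least $b|\cO|/2$ on $\cC$.

If $C$ is a component of the reduced divisor $T_r$, we replace the local equation of $T_r$ by its derivative in the first variable. This computes the degree of $T_r$ plus that of the logarithmic cotangent bundle of the first factor, which only increases the answer.

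\smallskip
\emph{Non-cuspidal intersections.} These correspond to isogenies $\beta:E\to E'$ of degree $r$ with $\beta\notin\Q\phi$ and $\beta\iota=\iota'$. They are transverse, since distinct automorphisms of the upper half plane which agree at a point have different derivatives there. Let $P(\phi,\beta)$ be the proportion of $\cO$ on which $\beta\iota=\iota'$. We must bound $b^{-1}\sum P(\phi,\beta)$, summed over isomorphism classes of pairs with $\deg\beta\leq Q$.

The determinant makes $\Lambda={\rm Hom}(H_1(E,\Z),H_1(E',\Z))$ a unimodular quadratic lattice. We write $(\ |\ )$ for the bilinear form and $\hat\psi$ for the adjugate of $\psi$. Put $t=(\phi|\beta)$, so that $t^2<4br$. The lattice
\[
\cK=\{(x,y)\in\Z^2\mid x\phi\iota+y\iota'=0\}
\]
depends only on $C$; let $I$ be its index. We claim that for fixed $(t,r)$,
\begin{equation}\label{fixedtr}
\sum P(\phi,\beta)\lesssim\sqrt{bQ}/I.
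\end{equation}

Suppose that $\beta\iota=\iota'$. Let $\cH=\Z\phi+\Z\beta_1$ be the saturation of $\Z\phi+\Z\beta$ in $\Lambda$. Write $\beta=\lambda\phi+e\beta_1$, and put $e_0=(e,n)$ and $\Pi=\cH^\perp$. Choose $\rho\in\Lambda$ with $(\phi|\rho)=0$ and $(\beta_1|\rho)=1$. For $\pi\in\Pi$, the pair $A=\hat\rho\pi$, $A'=\rho\hat\pi$ satisfies
\[
\psi A-A'\psi=(\psi|\rho)\pi-(\psi|\pi)\rho\qquad(\psi\in\Lambda).
\]
So it lies in $\cR$, and $\beta A-A'\beta=e\pi$. Thus the image of the homomorphism $(A,A')\mapsto\beta A\iota-A'\iota'$ contains $e\Pi\iota$. As the units have density $N^{-o(1)}$ in $\cR/n$, we get $P(\phi,\beta)\lesssim1/|e\Pi\iota|$.

The sublattice $\fa=\{\psi\in\Lambda\mid\psi\iota=0\}$ consists of the maps factoring through $E/\iota(G)$. It has index $N^2$ and dual $\fa/N$. Since $\Lambda/\Pi$ is dual to $\cH$,
\[
N^2/|\Pi\iota|=[\Lambda:\Pi+\fa]=[N^{-1}(\cH\cap\fa):\cH]=N^2/|\cH\iota|.
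\]
The same argument applied to $eG$ gives $|e\Pi\iota|=|e\cH\iota|$. Modulo $e\cH\iota$, the group $\Z\phi\iota+\Z\iota'$ of order $I$ becomes cyclic and is killed by $e_0$. Hence $P(\phi,\beta)\lesssim e_0/I$.

The class of $\lambda$ modulo $e_0$ is determined by $C$, because $\lambda\phi\iota=\iota'$ on $G[e_0]$. Fix a representative $\lambda_0$. Then $\beta'=(\beta-\lambda_0\phi)/e_0$ is an isogeny, and $\alpha=\hat\phi\beta'$ has a prescribed minimal polynomial, of discriminant $O(bQ/e_0^2)$. By the usual upper bound for class numbers, there are $\lesssim\sqrt{bQ}/(e_0f)$ pairs $(E,\alpha)$ for which $f$ is the largest integer dividing $\alpha$. For each there are $\lesssim f$ choices of the cyclic subgroup $\ker\phi\subset\ker\hat\alpha$. Summing over $f$, which divides the discriminant, and over $e_0\mid n$, we obtain $(\ref{fixedtr})$.

Now we count the pairs $(t,r)$ that occur. After identifying Tate modules, two admissible $\beta$ differ by an element of $\fa\otimes\hat\Z$. The quadratic form is divisible by $N$ on $\fa$, and $x\phi+y\beta\in\fa$ for $(x,y)\in\cK$. It follows that $xt+yr$ is constant modulo $N$ for each $(x,y)\in\cK$. So $(t,r)$ lies in one coset of $N\cK^\vee$. The values of $t$ are thus spaced by $u=N/\ord(\phi\iota)$, and for fixed $t$ those of $r$ are spaced by some $u'\leq N$, where $uu'=N^2/I$. Since $\ord(\phi\iota)\geq\max\{m,n/b\}$, we have $u\leq\sqrt{bN}$. Moreover, if any pair occurs, the image of $\cK$ in $\fa$ has Gram determinant $I^2(4br-t^2)\geq N^2$, whence $I\gg N/\sqrt{bQ}$. Therefore
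\[
\frac1b\sum P(\phi,\beta)\lesssim\frac{\sqrt{Q/b}}{I}\Big(1+\frac{\sqrt{bQ}}u\Big)\Big(1+\frac Q{u'}\Big)\ll\frac QN+\frac{Q^2}{N^2}\ll\frac{N^\delta Q}N.
\]

\smallskip
\emph{Cuspidal intersections.} Near a cusp of $X$ the universal curve is a Tate curve, on which $\iota(G)$ is generated by the $w'$-th roots of unity and a local parameter. This parameter is a root of unity times $q^{1/w}$; here $ww'=N$ and $w,w'\geq m$. Near a pair of cusps with parameters $t_1,t_2$, an isogeny of degree $r$ is induced by $z\mapsto z^{\pm a}$, where $r=aa'$ and $q_1^a=q_2^{a'}$. For a given sign, compatibility with the level structures determines $a$ modulo $w'$ and $a'$ modulo $w$, and is then a single equation $t_1^a=\zeta t_2^{a'}$.

At a cusp of $\cC$, the functions $t_1,t_2$ are monomials in a local parameter, of degrees $e_1,e_2$ say. So this equation (or its logarithmic derivative $at_1^a$, if the equation holds identically) vanishes to order at most $(e_1+e_2)\min\{a,a'\}$. Over the given residue classes,
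\[
\sum_{aa'\leq Q}\min\{a,a'\}\ll\sqrt Q+\frac Qm+\frac{Q^{3/2}}N\ll\sqrt Q+\frac{N^\delta Q}m.
\]
Finally, the sum of $e_1+e_2$ over the cusps of $\cC$, divided by the degree of $L_1$, is $\lesssim N/g\lesssim1/n$. This completes the proof.
\end{proof}

\begin{lem}\label{nef}
If $s$ is of type $B$, then $\kappa_B(L_1+L_2)-s$ is nef on $X\times X$, where
\[
\kappa_B=N^{3\delta}\Big(\frac1N+\frac1{n\sqrt B}\Big).
\]
\end{lem}

\begin{proof}
Take a rational $\kappa\asymp N^{-\delta}\kappa_B$. On a product of two components, $\kappa M(L_1+L_2)$ has asymptotically $\kappa^2g^2M^2$ sections. By $(\ref{moments})$, the number $(\ref{conditions})$ of conditions there is $\lesssim gM^2(\kappa R/m+1/B+1/m)$. This is smaller, since $g=mn^2N^{o(1)}$. Hence $\kappa(L_1+L_2)-s$ is equivalent to an effective $\Q$-divisor $Y$. Averaging over conjugates, we may take $Y$ to be defined over $\Q$.

Fibres meet $Y$ nonnegatively. Let $C$ be any other irreducible curve, and $y\geq0$ its multiplicity in $Y$. Adjunction gives $C^2\geq-(L_1+L_2)\cdot C$, so $Y\cdot C\geq-y(L_1+L_2)\cdot C$. This suffices if $y\leq N^{\delta/2}\kappa$. The remaining curves $C$ together form a curve $Z$ as in Lemma~\ref{rigid}, because $Y$ has degree at most $\kappa g$ over each factor of a product of components. So they are special, with $|C|\leq g^2$. Lemma~\ref{count}, applied to dyadic ranges of $r$, then gives $s\cdot C\leq\kappa_B|C|$.
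\end{proof}

We come to the two inequalities. Let $D'$ be a sum of $d'$ distinct non-cuspidal points of $X'$, with $e$ of them on each component, all of the same height $h\geq n\log N$. Suppose that $\gamma_1,\dots,\gamma_J\in\cA$ normalize $H'$ and that the divisors $\gamma_iD'$ are pairwise disjoint. Put $\Omega=\sum(x,y)$, summed over the ordered pairs of distinct points of $D'$.

\begin{lem}\label{vojta}
Let $\kappa,\nu$ be positive rational numbers.

{\rm(a)} If $s$ is of type $B$ and $\kappa>\theta\kappa_B+\nu Jd'/V'$, then
\[
J\nu^2\Big(-\la D',sD'\ra-\nu d'\|D'\|^2-4\kappa d'^2h\Big)\lesssim V'\Big(\frac1B+\kappa^2R\Big).
\]

{\rm(b)} If $e\geq2$ and $1\geq\kappa>(g/g')\kappa_1+\nu Jd'/V'$, then
\[
J\nu^2\Big((1-\nu)\Omega-\nu e\|D'\|^2-4\kappa ed'h\Big)\lesssim V'.
\]
\end{lem}

\begin{proof}
In case (b) let $s=T_1$, the diagonal. The pull-back of $s$ from $X'\times X'$ to $X\times X$ is $\sum_{\gamma\in H'}\gamma s$. In case (b), at most $g/g'$ of these terms meet a given product of components. Put $\tilde D=\sum\gamma_iD'$, which is numerically equivalent to $(Jd'/V')L$. By Lemma~\ref{nef} and the hypothesis, $\kappa(L_1+L_2)-s$ is ample, and remains so after subtracting either or both of the pull-backs of $\nu\tilde D$. Let $M$ be large and divisible, and put $\rho=\nu M$. By Serre vanishing and the Koszul complex, $\cS_M$ surjects onto the sections of $M(\kappa(L_1+L_2)-s)$ over the finite scheme $\rho\tilde D\times\rho\tilde D$.

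For each point $p$ of $D'$ take $\rho$ indices $a$, said to lie over $p$. For each of them take variables $x_a,y_a$ on the component of $p$. The \emph{base point} is given by $x_a=y_a=p$. In case (a) allow all pairs $(a,b)$ of indices. In case (b) allow the pairs lying over distinct points of one component. Form the square determinant
\[
\Phi=\det\big(F_l(\gamma_ix_a,\gamma_iy_b)\big).
\]
Its rows are indexed by $i\leq J$ and the allowed pairs, and the $F_l$ are members of the basis in Lemma~\ref{siegel}, to be chosen shortly.

For each allowed pair, $\Phi$ vanishes along $JMs$ in the variables $(x_a,y_b)$. It also vanishes along $x_a=x_{a'}$, to order at least $J$ times the number of $b$ for which both $(a,b)$ and $(a',b)$ are allowed, since that many pairs of rows coincide. In case (a) this order is $J\rho d'$. In case (b) it is $J\rho(e-1)$ if $a,a'$ lie over the same point, and $J\rho(e-2)$ if they lie over distinct points of one component. The same holds for the variables $y_b$.

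Divide $\Phi$ by local equations of all these divisors. By Newton interpolation in each variable, the value of the quotient at the base point is a nonzero multiple of the following determinant: that of the Taylor coefficients of $F_l$, of order less than $\rho$ in each variable, at the points $(\gamma_ip,\gamma_ip')$ under the allowed pairs. Here $F_l$ is regarded as a section of $M(\kappa(L_1+L_2)-s)$. By the surjectivity above, the $F_l$ can be chosen to make this determinant nonzero.

We have $h(\Phi)\leq{\mathcal B}M^3+O(M^2\log M)$. Apply Lemma~\ref{schwarz} at the base point, divide by $M^3$, and let $M\to\infty$. As $h+O(n)\leq2h$, we find in the two cases that
\begin{gather*}
J\nu^2\big((sD',D')+\nu d'(D',D')-4\kappa d'^2h\big)\leq{\mathcal B},\\
J\nu^2\big(\Omega+\nu(e-1)(D',D')-\nu\Omega-4\kappa(e-1)d'h\big)\leq{\mathcal B}.
\end{gather*}
By $(\ref{nt})$, $(\,,)\geq-\la\,,\ra$ on effective divisors, and both assertions follow.
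\end{proof}

\section{A Lower Bound on the Degree of a Point}

Both theorems will follow from Lemma~\ref{large} and the next statement.

\begin{prop}\label{degree}
If $24\mid m$ and $N$ is large in terms of $\eps$, then every non-cuspidal point of $X$ has degree greater than $N^{2/3-\eps}$ over $\Q$.
\end{prop}

\begin{proof}
Suppose that $(E,\iota)$ is defined over a field $k$ of degree at most $N^{2/3-\eps}$. By Lemma~\ref{large}, $E$ does not have CM.

\medskip
\emph{Step 1: Normalization.} For a prime $\ell$, the curves isogenous to $E$, taken modulo isogenies of degree prime to $\ell$, are the vertices of a tree. The stabilizer in ${\rm Gal}(\bar\Q/\Q)$ of the isogeny class acts on this tree. The orbit of $E$ is finite, and is a single vertex for almost all $\ell$. Its centre, a vertex or the midpoint of an edge, is fixed. For each $\ell\nmid N$, move $E$ to the last vertex on the path towards the centre. These paths are fixed by ${\rm Gal}(\bar\Q/k)$, so we have replaced $E$ by a $k$-isogenous curve, which still contains $G$.

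Now the prime-to-$N$ part of the degree of any cyclic isogeny from $E$ to a conjugate is squarefree. The classes of these degrees modulo squares form a group of order at most $[k:\Q]$. By linear algebra over $\Z/2$, there are at most $\log_2N$ primes such that each nontrivial class has odd valuation at one of them. Let $S$ consist of these primes, the primes dividing $N$, and the primes up to $\log N$. Then $|S|\ll\log N$, and there is no cyclic isogeny between conjugates of $E$ whose degree exceeds $1$ and is prime to $S$.

Let $D$ be the Galois orbit of $(E,\iota)$ on $X$. Let $d\leq N^{2/3-\eps}$ be its degree, and $h=h(j_E)$. Since $X$ is a fine moduli curve, Lemma~\ref{large} gives
\begin{equation}\label{hlarge}
dh\gtrsim V/m,
\end{equation}
and in particular $h\geq n\log N$. Let $H$ be the stabilizer of $D$ in $\cA$, and $H_0=H\cap\cZ$. Write
\[
m=N^\mu,\quad|H|=N^\alpha,\quad|H_0|=N^\beta,\quad\lambda=\max\{\mu,\beta\},\quad\omega=\max\{0,\tfrac16-\tfrac\lambda2\}.
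\]
As $H$ acts freely on $D$, and $H/H_0\subset\cA/\cZ$, we have
\begin{equation}\label{exps}
\beta\leq\alpha\leq\tfrac23-\eps,\qquad\alpha\leq\beta+3\mu+o(1),\qquad\mu+2\omega\leq\tfrac12.
\end{equation}

For $H'\subset H$, the divisor $D$ is the pull-back of a divisor $D'$ on $X'$ of degree $d'=d/\theta$, and $\la D,sD\ra=\theta\la D',sD'\ra$ for every Hecke correspondence $s$. We will use Lemma~\ref{vojta} with one of two choices of $H'$. By $(\ref{sizes})$, the number $J_{\max}$ of available disjoint translates is as follows.
\begin{itemize}
\item[(I)] $H'=H_0$, with translates by $\cA$: here $J_{\max}\gtrsim N^{1+2\mu-\alpha}$.
\item[(II)] $H'=H$, with translates by $\cZ$: here $J_{\max}\gtrsim N^{1-\mu-\beta}$.
\end{itemize}

\medskip
\emph{Step 2: The class of $D$ is not too small.} We will show that
\begin{equation}\label{lower}
\|D\|^2\geq N^{-\omega-\delta}dh.
\end{equation}
Suppose not. Make choice (I) if $\alpha\leq\mu+\lambda$, and (II) otherwise. By $(\ref{nt})$ and $(\ref{self})$,
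\[
\Omega\geq-\|D'\|^2-\sum_{x\in D'}(x,x)\gg d'h.
\]
In particular $e\geq2$. Note also that $e=dg'/V\lesssim d/\max\{\theta,m\}$. Take
\[
\kappa\asymp N^{-\delta}/e,\qquad\nu\asymp\min\{N^{-\delta},N^\omega/e\},\qquad J=\lceil mN^\delta/\nu^2\rceil.
\]

We check that $J\leq J_{\max}$. We have $J/m\ll N^{3\delta}+N^{\delta+\lambda-1/3}e^2$. In case (I), $J_{\max}/m\gtrsim N^{1-\lambda}\geq N^{1/3}$ and $e\lesssim N^{2/3-\eps-\lambda}$, which is enough. In case (II), $J_{\max}/m\gtrsim N^{1-2\mu-\lambda}$, where $2\mu+\lambda\leq\frac32\alpha\leq1-\eps$, and $e\leq N^{2/3-\eps-\mu-\lambda}$. This is again enough.

The hypothesis on $\kappa$ in Lemma~\ref{vojta}(b) holds, because
\[
e(g/g')\kappa_1\lesssim N^{3\delta}d/N,\qquad e\nu Jd'/V'\lesssim N^{2\delta}me^2d/N^2\lesssim N^{2\delta-3\eps}.
\]
The terms $\nu e\|D'\|^2$ and $\kappa ed'h$ are $o(d'h)$. So the lemma gives $mN^\delta d'h\lesssim V'$, contradicting $(\ref{hlarge})$. This proves $(\ref{lower})$.

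\medskip
\emph{Step 3: A negative correlation.} Put $A=N^{1/3-\omega}$ and $B=N^{2/3-\omega}$. We will find $s$ of type $B$ with
\begin{equation}\label{negative}
-\la D,sD\ra\geq\|D\|^2/(20\log N).
\end{equation}
Throughout this step, the indices $r$ and the primes $\ell$ are prime to $S$.

Let $Z$ be a nonnegative combination of the correspondences $\la a\ra T_r^\cyc$ with $r\leq N^2$, which sends each point to a divisor of degree $\lesssim AR$. Let $c(Z)$ be the total coefficient of the terms with $r=1$ and $\la a\ra D=D$. By Step 1, every other term moves $D$ to a disjoint divisor. The points of that divisor have height $\ll h+\log N\ll h$, by Faltings' isogeny lemma. By $(\ref{mumford})$, these terms contribute $\lesssim ARd^2h/V\lesssim N^{\delta-\omega-\eps}dh$ to $\la D,ZD\ra$. In view of $(\ref{lower})$,
\begin{equation}\label{positivity}
\la D,ZD\ra\leq(c(Z)+o(1))\|D\|^2.
\end{equation}

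Fix a smooth nonincreasing function $W$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, and put $t_Q=\sum_rW(r/Q)T_r/r$. The operator $t_R$ is normal on $\Jac(\Q)\otimes\C$, and its eigenvalues are
\[
\frac1{2\pi i}\int_{(1)}L^S(f,1+z)\widetilde W(z)R^z\,dz,
\]
where $\widetilde W$ is the Mellin transform and $L^S$ omits the Euler factors in $S$. By $(\ref{kato})$ there is no pole at $z=0$, so we may move the contour to $\Re z=-\frac12+\frac\delta4$. There the omitted factors are at most $\prod_{p\in S}(1+p^{-\delta/4})^2\lesssim1$. Since $f$ has level at most $N$, the convexity bound gives $|L(f,1+z)|\lesssim N^{1/2-\delta/8}(1+|z|)^2$. So $t_R$ has norm at most $N^{-\delta/4}$.

For $\ell\leq A$, let $\epsilon_\ell=1$ if $\la\ell\ra D=D$, and $\epsilon_\ell=0$ otherwise. Put
\[
u=\Big(1-\sum_{\ell\leq A}\frac{T_\ell-\epsilon_\ell}{\ell}\Big)t_R.
\]
With $P=\sum_{\ell\leq A}T_\ell/\ell$, applying $(\ref{positivity})$ to $P^*P$ gives $\|PD\|\lesssim\|D\|$. Hence $\|uD\|=o(\|D\|)$. On the other hand, by $(\ref{hecke})$,
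\[
\frac{T_\ell}\ell t_R=\sum_{\ell\mid r}W\Big(\frac r{\ell R}\Big)\frac{T_r}r+\frac{\la\ell\ra}\ell t_{R/\ell}.
\]
Call $r$ \emph{rough} if all its prime factors exceed $A$. Then $uD=(1+s'+s''-Z)D$, where
\begin{align*}
s'&=\sum_{1<r\leq B,\ r\text{ rough}}\frac{T_r}r,\\
s''&=\sum_{r>B,\ r\text{ rough}}W\Big(\frac rR\Big)\frac{T_r}r+\sum_{\ell\leq A}\frac{\epsilon_\ell}\ell(t_R-t_{R/\ell}),\\
Z&=\sum_{r\text{ not rough}}\Big(\sum_{\ell\mid r,\ \ell\leq A}W\Big(\frac r{\ell R}\Big)-W\Big(\frac rR\Big)\Big)\frac{T_r}r+\sum_{\ell\leq A}\frac{1-\epsilon_\ell}\ell\la\ell\ra t_{R/\ell}.
\end{align*}
All the coefficients are nonnegative. Only the terms $r=a^2$ with $a>\log N$ contribute to $c(Z)$, so $c(Z)=o(1)$, and $(\ref{positivity})$ gives $\la D,ZD\ra\leq o(\|D\|^2)$.

Let $\Sigma$ be the sum of $1/r$ over the indices occurring in $s'$, and $\Sigma'$ the part of this sum with $\la r\ra D=D$. Since $B\leq A^3$, these indices have at most two prime factors. By $(\ref{hecke})$, $c(s'^*s')\leq\Sigma+o(1)$ and $c(s'^2)\leq\Sigma'+o(1)$. If $B\leq A^y$ with $2\leq y\leq3$, then Mertens' theorem gives
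\[
\Sigma\leq\log y+\tfrac12\log^2(y-1)+o(1).
\]
If $|H_0|\leq AN^{-\delta}$, then $\Sigma'\ll|H_0|(1/A+(\log N)/n)=o(1)$, and we take $y=3$. Otherwise $\lambda\geq\frac13-\omega-\delta$, which forces $\omega\leq\delta$, and we take $y=2.01$. In either case $\Sigma+\Sigma'<1.4$. By Cauchy-Schwarz and $(\ref{positivity})$,
\[
|\la D,s'D\ra|\leq\tfrac12\|D\|\,\|(s'+s'^*)D\|\leq\sqrt{0.7+o(1)}\,\|D\|^2.
\]

Pairing $uD$ with $D$, we conclude that $-\la D,s''D\ra\geq\|D\|^2/10$. The correspondence $s''$ involves only $B\leq r\leq R$, with coefficients at most $(\log N)/r$. A rational approximation to $s''/\log N$ satisfies $(\ref{negative})$.

\medskip
\emph{Step 4: The contradiction.} This time make choice (I) if $\alpha\leq\mu+\frac13-2\omega+2\beta$, and (II) otherwise. Write $\theta=N^\vartheta$, and take $J=\lceil N^{\gamma-\delta}\rceil$, where $\gamma$ is the largest of
\[
\gamma'=\mu+\tfrac23+2\omega-2\vartheta,\qquad\gamma''=\mu+\tfrac13+\omega,\qquad\gamma'''=3\mu-\tfrac13+2\omega.
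\]
We first check that $J\leq J_{\max}$, using $(\ref{exps})$ and the fact that $\lambda+2\omega=\frac13$ whenever $\omega>0$.

In case (I) we need $\gamma\leq1+2\mu-\alpha$. For $\gamma'$ this is the definition of the case. For $\gamma'''$ it follows from $\alpha+\mu+2\omega\leq\frac76$. For $\gamma''$ it reads $\alpha\leq\frac23+\mu-\omega$. This is clear if $\mu\geq\omega$, and otherwise $\alpha\leq\lambda+\mu+2\omega+o(1)=\mu+\frac13+o(1)$.

In case (II) we need $\gamma\leq1-\mu-\beta$. Here $\mu+2\beta<\frac13+2\omega$. Whether or not $\omega=0$, this implies $\mu+\beta\leq\frac13$ and $\mu+2\omega\leq\frac13$. So $\gamma''$ and $\gamma'''$ are at most $\frac23\leq1-\mu-\beta$, while $\gamma'\leq6\omega-\mu-4\beta\leq1-\mu-\beta$.

Now apply Lemma~\ref{vojta}(a) to the correspondence $s$ of Step 3, with $\nu$ close to $1/(50d'\log N)$ and $\kappa$ close to $2\theta(\kappa_B+J/V)$. Its hypothesis holds, and
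\[
\kappa d'\lesssim N^{3\delta-\eps}\big(N^{-1/3}+N^{\mu-2/3+\omega/2}+N^{\gamma-4/3}\big).
\]
We have $\gamma\leq\mu+\frac23+2\omega$ and $\mu+3\omega\leq\frac23$. So $\kappa d'\lesssim N^{3\delta-\eps-\omega}$, and $\kappa d'^2h=o(\|D'\|^2/\log N)$ by $(\ref{lower})$. By $(\ref{negative})$, the left side in Lemma~\ref{vojta}(a) is therefore $\gtrsim J\|D'\|^2/d'^2$. Using $(\ref{lower})$ and $(\ref{hlarge})$, we obtain
\begin{align*}
N^{\gamma-\mu-\omega-2\delta}&\lesssim d'^2/B+(\kappa d')^2R\\
&\lesssim N^{7\delta-2\eps}\big(N^{2/3+\omega-2\vartheta}+N^{1/3}+N^{2\mu-1/3+\omega}+N^{2\gamma-5/3}\big).
\end{align*}
Each of the four exponents in parentheses is at most $\gamma-\mu-\omega$. For the first three this is the definition of $\gamma$. For the last it follows from $\gamma\leq\mu+\frac23+2\omega$ and $2\mu+3\omega\leq1$. Thus $N^{2\eps}\lesssim N^{9\delta}$, which is false for large $N$.
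\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{hybrid}]
The field $k'=k(E[24])$ has degree $O(d)$, and $G=E(k')_\tor$ has $24\mid m$. By Proposition~\ref{degree}, either $|G|$ is bounded in terms of $\eps$, or $|G|^{2/3-\eps}\ll d$. Since $E(k)_\tor\subset G$ and $\eps$ is arbitrary, Theorem~\ref{main} follows.

For Theorem~\ref{hybrid}, take $G=E(k)_\tor$. If $N<c_0d\log2N$, then $N\ll d\log2d$. Otherwise Lemma~\ref{large} gives $N\leq n^2\ll_\eps\sigma^{2+2\eps}$, and we combine this with Theorem~\ref{main}.
\end{proof}

\end{document}
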